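\documentclass[letterpaper, oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[mathscr]{euscript}
\usepackage{tikz-cd}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\an}{\mathscr{S}}
\newcommand{\ZZZ}{\mathfrak{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aug}{\mathrm{aug}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\cdga}{\mathrm{cdga}}
\newcommand{\bU}{\overline{U}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\CAlg}{CAlg}
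\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Cobar}{Cobar}

\newtheorem{theorem}{Theorem}
\newtheorem{Itheorem}{Theorem}
\renewcommand{\theItheorem}{\Alph{Itheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Formality is compatible with additivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

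\begin{abstract}
We prove that, in characteristic zero, linear symmetric monoidal equivalences between the $\infty$-categories of $\PP_n$-algebras and $\EE_n$-algebras are the same as formality morphisms of the little disks operad. In particular, the Grothendieck--Teichm\"uller group is the group of symmetric monoidal autoequivalences of rational $\EE_2$-algebras. We use this to prove Safronov's conjecture that formality intertwines Poisson additivity with Dunn additivity, and we determine exactly which formality morphisms have this property. As an application, we show that quantization commutes with derived centers for $n\geq 2$. This identifies the $\EE_n$-Hochschild complex of a smooth commutative algebra, with its full $\EE_{n+1}$-structure, with shifted polyvector fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The center of an $\EE_n$-algebra is by construction an $\EE_1$-algebra in $\EE_n$-algebras. It becomes an $\EE_{n+1}$-algebra through the Dunn--Lurie additivity equivalence $D$ \cite[Theorem 5.1.2.2]{HA}. Shifted Poisson algebras behave in the same way: P.~Safronov \cite{Saf1} and, independently, N.~Rozenblyum identified $\PP_{n+1}$-algebras with $\EE_1$-algebras in $\PP_n$-algebras. We write $\add$ for Safronov's equivalence. S.~Farr \cite{Far} recently showed that it takes the explicit convolution complex of \cite{CW,MS1} to the center of a $\PP_n$-algebra. For a smooth algebra with zero bracket, the Poisson center is therefore the algebra of polyvector fields.

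For $n\geq2$, the two theories are linked by the formality of the little disks operad \cite{Tam,Kon,LV}. Formality gives a symmetric monoidal equivalence $\Phi_n$ from $\PP_n$-algebras to $\EE_n$-algebras, which is the basis of shifted deformation quantization \cite{CPTVV}. There are thus two ways to quantize a $\PP_{n+1}$-algebra. One can apply $\Phi_{n+1}$, or one can split off an $\EE_1$-direction and apply $\Phi_n$. In the conjecture following \cite[Theorem 2.22]{Saf1}, Safronov predicted that the results agree, that is, that the square
\begin{equation}\label{square}
\begin{tikzcd}[column sep=large]
\Alg^{\aug}_{\PP_{n+1}} \arrow[r,"\add"] \arrow[d,"\Phi_{n+1}"'] & \Alg_{\EE_1}(\Alg^{\aug}_{\PP_n}) \arrow[d,"\Alg_{\EE_1}(\Phi_n)"]\\
\Alg^{\aug}_{\EE_{n+1}} \arrow[r,"D"'] & \Alg_{\EE_1}(\Alg^{\aug}_{\EE_n})
\end{tikzcd}
\end{equation}
commutes. Here non-unital algebras are regarded as augmented algebras. This square is what one needs in order to turn a computation of Poisson centers into a computation of Hochschild complexes as $\EE_{n+1}$-algebras. Its sides have very different origins: $\add$ comes from Koszul duality, $D$ from products of cubes, and $\Phi_n$ from configuration space integrals or a Drinfeld associator.

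We prove the conjecture by classifying all symmetric monoidal equivalences that could appear in \eqref{square}. Let $\HH$ be a Hopf operad with $\HH(0)=\HH(1)=\QQ$ and finite-dimensional components, such as $\PP_n$. Let $\langle\HH\rangle$ be its Sullivan realization over a field $\kk$ of characteristic zero. In Section \ref{sec:operations}, we show that $\langle\HH\rangle$ is the operad of monoidal natural operations on the underlying complex of an $\HH$-algebra. In Section \ref{sec:forgetful}, we recover the underlying complex from the symmetric monoidal $\infty$-category alone, up to an automorphism of $\kk$. We call an equivalence \emph{linear} if it preserves underlying complexes; over $\QQ$ this is automatic.

\begin{Itheorem}[Theorem \ref{thm:main} and Corollary \ref{cor:GT}]\label{thmA}
Let $\OO$ be an operad in spaces with $\OO(0)\simeq\OO(1)\simeq\ast$. The space of linear symmetric monoidal equivalences $\Alg_{\HH}\to\Alg_{\OO}$ is equivalent to the space of operad maps $\OO\to\langle\HH\rangle$ that induce quasi-isomorphisms $C_\ast(\OO(r);\kk)\to\kk\otimes\HH(r)$. The same holds for augmented algebras. For $n\geq 2$ there is an equivalence of groups
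\[
\Aut^{\otimes}\bigl(\Alg_{\EE_n}(\Mod_\QQ)\bigr)\simeq\Aut(\EE_n^{\QQ}).
\]
For $n=2$, its group of components is the Grothendieck--Teichm\"uller group $\GT(\QQ)$.
\end{Itheorem}

Theorem \ref{thmA} makes the graph complex computations of B.~Fresse, V.~Turchin and T.~Willwacher \cite{FW1,FW2,FTW1} applicable to functors, such as the composite around \eqref{square}, that are not constructed from maps of Hopf operads. Call a linear equivalence $\Phi_n$ \emph{normalized} if it takes the Poisson bracket to the Browder bracket. Call it \emph{even} if it takes negation of the bracket to reflection of the disks. For $n\geq3$ there is exactly one normalized even equivalence $\Phi_n^{\can}$. It is defined over $\QQ$, and over $\mathbb R$ it is given by Kontsevich's formality morphism. Our main result is the following.

\begin{Itheorem}[Theorem \ref{thm:additivity}]\label{thmB}
Let $n\geq2$, and let $\Phi_n$ and $\Phi_{n+1}$ be normalized. The square \eqref{square} of symmetric monoidal functors commutes if and only if $\Phi_{n+1}\simeq\Phi_{n+1}^{\can}$. In particular, Safronov's conjecture holds for Kontsevich's formality morphisms in all dimensions, and for arbitrary normalized formality morphisms if $n\not\equiv2 \pmod 4$.
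\end{Itheorem}

If $n\equiv 2\pmod 4$, the normalized $\Phi_{n+1}$ form a one-parameter family, and exactly one member makes the square commute. There is no condition on $\Phi_n$. Thus Tamarkin's formality of $\EE_2$, for any Drinfeld associator, becomes Kontsevich's formality of $\EE_3$ after adding one direction. We also obtain a uniqueness theorem for Poisson additivity itself (Corollary \ref{cor:unique}).

Finally, in Section \ref{sec:centers} we combine Theorem \ref{thmB} with Farr's computation.

\begin{Itheorem}[Corollaries \ref{cor:center}, \ref{cor:HKR} and \ref{cor:conjugate}]\label{thmC}
Let $n\geq2$ and let $\Phi_n$ be normalized.
\begin{enumerate}
\item For every augmented $\PP_n$-algebra $A$, there is an equivalence of $\EE_{n+1}$-algebras $\ZZZ(\Phi_nA)\simeq\Phi^{\can}_{n+1}\ZZZ(A)$.
\item If $A$ is a smooth finitely presented commutative $\kk$-algebra, its $\EE_n$-Hochschild complex is equivalent as an $\EE_{n+1}$-algebra to $\Phi_{n+1}^{\can}\bigl(\Sym_A(\Der_\kk(A)[-n])\bigr)$, where polyvector fields carry the Schouten bracket.
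\item Rational $\EE_2$-algebras that are conjugate under the unipotent group $\GT_1(\QQ)$ have equivalent centers as $\EE_3$-algebras.
\end{enumerate}
\end{Itheorem}

Two parts of the higher formality statement (2) were known. B.~To\"en \cite{Toe} treated the underlying Lie algebras. D.~Calaque and T.~Willwacher \cite{CW} proved the analogous statement for Tamarkin's homotopy $\PP_{n+1}$-structure on the Poisson deformation complex. The problem of comparing that structure with the $\EE_{n+1}$-structure on Hochschild cochains is raised in \cite[Section 6]{GTZ}.

A precursor of Theorem \ref{thmB} is the compatibility of Lie additivity with Dunn additivity in \cite[Appendix A]{Far}. P.~Boavida de Brito and G.~Horel \cite{BH} transported the Grothendieck--Teichm\"uller action from $\EE_2$ to $\EE_n$ in order to prove formality. The use of an involution to remove an ambiguity is taken from \cite{FW1}, and Safronov observed in \cite{Saf2} that $\add$ respects the relevant involutions. The proof of Theorem \ref{thmA} follows the pattern of classical Tannakian reconstruction.

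\medskip
\noindent\textbf{Conventions.} The field $\kk$ has characteristic zero. Complexes are cochain graded, and $\Mod_R$ is the derived $\infty$-category of a commutative dg algebra $R$. We write $\cdga_\kk$ for the 1-category of commutative dg $\kk$-algebras, $\CAlg_\kk$ for its $\infty$-category, and $\an$ for spaces. Tensor products of complexes are derived.

A \emph{tensor functor} is a symmetric monoidal functor. For lax symmetric monoidal functors $F$ and $G$, we write $\Nat^{\otimes}(F,G)$ for the space of monoidal transformations. For plain functors to $\Mod_\kk$, we write $\nat(F,G)$ for the spectrum of natural transformations. Functor categories and Day convolution are formed in a larger universe.

Operads have one color. We regard operads in spaces interchangeably as simplicial operads, as $\infty$-operads with one distinguished color, and as product-preserving functors $T\to\an$, where $T$ is the algebraic theory of operads \cite{Ber,CHH}. Such an operad $\OO$ is \emph{unitary} if $\OO(0)\simeq\OO(1)\simeq\ast$. Both $\EE_n$ and $\PP_n$ include a nullary unit, and the bracket $b_n$ of $\PP_n$ has degree $1-n$.

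\section{Background}

\subsection{Hopf operads and their algebras}

\begin{definition}
A \textbf{finite Hopf operad} is an operad $\HH$ in counital cocommutative dg coalgebras over $\QQ$ such that $\HH(0)=\HH(1)=\QQ$ and every $\HH(r)$ is finite-dimensional.
\end{definition}

The main example is $\PP_n$, where the product $m$ and the bracket have coproducts $m\otimes m$ and $b_n\otimes m+m\otimes b_n$.

Let $\Alg_\HH$ be the localization of the category of dg $\HH$-algebras over $\kk$ at the quasi-isomorphisms. The coproduct of $\HH$ makes it symmetric monoidal. For a unitary operad $\OO$ in spaces, let $\Alg_\OO=\Alg_\OO(\Mod_\kk)$ with its pointwise tensor product \cite[Section 3.2.4]{HA}. In both cases the unit $\kk$ is initial, and the forgetful functor $U$ to $\Mod_\kk$ is a conservative tensor functor which preserves limits and sifted colimits. The free algebras on a complex $X$ are
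\begin{equation}\label{free}
\bigoplus_{r\geq0}\HH(r)\otimes_{\Sigma_r}X^{\otimes r}
\qquad\text{and}\qquad
\bigoplus_{r\geq0}\bigl(C_\ast(\OO(r);\kk)\otimes X^{\otimes r}\bigr)_{h\Sigma_r}.
\end{equation}
We write $\Alg^{\aug}_\HH$ and $\Alg_\OO^{\aug}$ for the slices over $\kk$. On these, $U$ splits as $\kk\oplus\bU$, and the augmentation ideal $\bU$ identifies augmented algebras with non-unital ones. The left adjoint of $\bU$ is given by the same free algebras, with augmentation ideal the sum over $r\geq1$.

The duals $\HH^c(r)=\Hom_\QQ(\HH(r),\kk)$ form a cooperad in $\cdga_\kk$. Equivalently, they form a functor $\HH^c\colon T^{\op}\to\cdga_\kk$ which takes finite products in $T$ to tensor products.

\begin{definition}
The \textbf{realization} of $\HH$ is the operad in spaces
\[
\langle\HH\rangle=\Map_{\CAlg_\kk}(\HH^c,\kk).
\]
An operad map $\varphi\colon\OO\to\langle\HH\rangle$ induces maps $C_\ast(\OO(r);\kk)\to\kk\otimes\HH(r)$. We call $\varphi$ a \textbf{$\kk$-equivalence} if all of these are quasi-isomorphisms.
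\end{definition}

\subsection{A reminder on formality morphisms}

Let $n\geq2$. A \textbf{formality morphism} is a $\kk$-equivalence $\varphi\colon\EE_n\to\langle\PP_n\rangle$. This is the usual notion of Hopf formality. Indeed, the Chevalley--Eilenberg complexes of the graded Drinfeld--Kohno Lie algebras $\mathfrak p_n(r)$ give a Sullivan resolution of $\PP_n^c$, so $\langle\PP_n\rangle$ is the operad $\mathrm{MC}_\bullet(\mathfrak p_n)$ of \cite{FW1}, formed over $\kk$. By Fresse's Quillen adjunction \cite[Chapter II.12]{Fre} and by \cite{FTW2}, homotopy classes of formality morphisms are isomorphisms between $\PP_n^c$ and the Sullivan model of $\EE_n$ in the homotopy category of dg Hopf $\Lambda$-cooperads.

We fix orientations of the spheres $\EE_n(2)\simeq S^{n-1}$ as in Appendix \ref{appendix}. The fundamental class is the Browder bracket $\beta_n$. Let $\rho$ be the reflection of $\EE_n$ in the first coordinate, and let $\tau$ be the automorphism of $\PP_n$ which negates the bracket and fixes the product.

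\begin{definition}
The \textbf{degree} of a formality morphism $\varphi$ is the scalar $\lambda\in\kk^\times$ with $\varphi_\ast\beta_n=\lambda b_n$. We call $\varphi$ \textbf{normalized} if $\lambda=1$, and \textbf{even} if $\varphi\rho$ is homotopic to $\tau\varphi$.
\end{definition}

The next theorem collects what we use from the rational homotopy theory of operads. Here $\GC_n^2$ is Kontsevich's complex of connected graphs with at least bivalent vertices, with coefficients in $\kk$.

\begin{theorem}[\cite{Fre}, \cite{FW1}, {\cite[Corollary 5]{FTW1}}, \cite{FW2}]\label{thm:FW}
Let $n\geq2$.
\begin{enumerate}
\item Formality morphisms exist. Their homotopy classes form a torsor under the group of homotopy automorphisms of the Hopf $\Lambda$-cooperad $\PP_n^c$, which is $\kk^\times\ltimes\exp H^0(\GC_n^2)$. The second factor preserves degrees. The first rescales the bracket, and $\lambda\in\kk^\times$ acts on graphs of loop order $g$ by $\lambda^g$.
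\item For $n\geq3$, the space $H^0(\GC_n^2)$ vanishes unless $n\equiv3\pmod4$. In that case it is one-dimensional, spanned by the $n$-gon, which has loop order one.
\item For $\kk=\QQ$, a formality morphism $\varphi$ identifies $\langle\PP_n\rangle$ with the rationalization $\EE_n^\QQ$, and $g\mapsto g\varphi$ is an equivalence from $\Aut(\EE_n^\QQ)$ to the space of formality morphisms. Moreover, $\pi_0\Aut(\EE_2^\QQ)\cong\GT(\QQ)$, and the subgroup preserving degrees is $\GT_1(\QQ)$.
\end{enumerate}
\end{theorem}

The introductions of these papers are phrased over $\QQ$. Their computations with Hopf cooperads, which give (1) and (2), take place over a ground field of characteristic zero. The following consequence is a form of the equivariant uniqueness statement in \cite{FW1}.

\begin{corollary}\label{cor:can}
For $n\geq3$, there is a unique homotopy class $\varphi_n^{\can}$ of normalized even formality morphisms. If $n\not\equiv3\pmod 4$, it is the only normalized class. Otherwise the normalized classes form a torsor under $(\kk,+)$.
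\end{corollary}

\begin{proof}
The normalized classes form a torsor under the additive group $N=H^0(\GC_n^2)$, which is $0$ or $\kk$. Since $\rho$ and $\tau$ both change the sign of the degree, $\iota(\varphi)=\tau\varphi\rho$ is an involution of this torsor. Its fixed points are the even classes. Conjugation by $\tau$ acts on $N$ by $-1$. Hence if $\iota(\varphi)=a\cdot\varphi$, then $\iota(c\cdot\varphi)=(a-c)\cdot\varphi$ for all $c\in N$. The only fixed point is $(a/2)\cdot\varphi$.
\end{proof}

By uniqueness, $\varphi_n^{\can}$ is compatible with field extensions. Over $\mathbb R$ it is Kontsevich's morphism. Indeed, a reflection changes the integral attached to a graph by one sign for each edge and each internal vertex, and this automorphism of the graph cooperad lifts $\tau$.

\subsection{Dunn additivity and Poisson additivity}\label{sec:add}

For a symmetric monoidal $\infty$-category $\cA$, let $\rev$ be the tensor autoequivalence of $\Alg_{\EE_1}(\cA)$ given by passing to the opposite algebra. It commutes with $\Alg_{\EE_1}(F)$ for every tensor functor $F$.

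The Dunn equivalence $D$ is restriction along the product of cubes $\EE_1\times\EE_n\to\EE_{n+1}$. It is a tensor equivalence over $\Mod_\kk$. The product of cubes is equivariant for reflection in the first coordinate, so
\begin{equation}\label{dunnrev}
D\circ\rho^\ast\simeq\rev\circ D
\end{equation}
as tensor functors.

We recall the description of $\add$ from \cite[Section 2]{Saf1}. An $(n-1)$-shifted Lie bialgebra is a dg Lie algebra $\g$ with a compatible conilpotent cobracket of degree $1-n$. Its cobar construction $\Sym(\g[-n])$ is an augmented $\PP_{n+1}$-algebra, whose differential comes from the cobracket and whose Poisson bracket extends the bracket of $\g$. This identifies a localization of the category of such bialgebras with $\Alg^{\aug}_{\PP_{n+1}}$. The enveloping algebra $\mathcal U(\g)$ is an associative algebra in coaugmented $\PP_n$-coalgebras. The Poisson cobar construction $\Cobar$ identifies a localization of the category of these coalgebras with $\Alg^{\aug}_{\PP_n}$. All three constructions are symmetric monoidal after localization, where bialgebras carry the direct sum.

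\begin{theorem}[{\cite[Propositions 2.17 and 2.18, Theorem 2.22]{Saf1}}]\label{thm:saf}
The resulting tensor functor
\[
\add\colon\Alg^{\aug}_{\PP_{n+1}}\longrightarrow\Alg_{\EE_1}(\Alg^{\aug}_{\PP_n}),\qquad \Sym(\g[-n])\longmapsto\Cobar(\mathcal U(\g)),
\]
is an equivalence. It preserves underlying commutative algebras, and in particular underlying complexes.
\end{theorem}

\begin{lemma}[compare {\cite[Section 1]{Saf2}}]\label{lem:addrev}
There is an equivalence of tensor functors $\add\circ\tau^\ast\simeq\rev\circ\add$.
\end{lemma}

\begin{proof}
Let $\g^-$ be $\g$ with the negated bracket and the same cobracket. Then $\Sym(\g^-[-n])=\tau^\ast\Sym(\g[-n])$. The identity of $\g$ extends to an isomorphism of associative algebras $\mathcal U(\g^-)\cong\mathcal U(\g)^{\op}$. Both sides are algebras in $\PP_n$-coalgebras, so their coproducts and cobrackets are determined on the generators $\g$, where they agree. These identifications are natural and compatible with direct sums. They are thus isomorphisms of symmetric monoidal functors between 1-categories, and they pass to localizations. The remaining steps in the definition of $\add$ apply a tensor functor to an associative algebra, and so commute with $\rev$.
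\end{proof}

\section{Tensor equivalences and formality morphisms}

Throughout this section, $\HH$ is a finite Hopf operad and $\OO$ is a unitary operad in spaces. A tensor equivalence $F$ between $\infty$-categories of algebras is \textbf{linear} if $UF\simeq U$ as plain functors. This is a property of $F$; no equivalence is chosen.

\begin{theorem}\label{thm:main}
There are equivalences, compatible with maps of operads $\OO$ and with automorphisms of $\HH$, between
\begin{enumerate}
\item the space of operad maps $\varphi\colon\OO\to\langle\HH\rangle$,
\item the space of tensor functors $\varphi^\ast\colon\Alg_\HH\to\Alg_\OO$ over $\Mod_\kk$, and
\item the space of tensor functors $\varphi^\ast\colon\Alg^{\aug}_\HH\to\Alg^{\aug}_\OO$ over $\Mod_\kk$.
\end{enumerate}
They identify the space of $\kk$-equivalences with the space of linear tensor equivalences, in both the unital and the augmented case. Every tensor equivalence becomes linear after twisting by a unique automorphism of $\kk$.
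\end{theorem}

The proof occupies Sections \ref{sec:natural}--\ref{sec:forgetful}.

\subsection{Natural operations}\label{sec:natural}

We first compute natural transformations without regard to monoidal structures. Our functors are not assumed to be enriched over $\kk$, which is why tensor powers of $\kk$ over $\QQ$ appear.

\begin{lemma}\label{lem:nat}
Let $I$ be a finite set.
\begin{enumerate}
\item Let $r\geq0$, $N=r|I|$ and $V\in\Mod_\kk$. For functors of $(A_i)\in(\Alg_\HH)^I$, we have
\[
\nat\Bigl(\bigotimes_{i}U(A_i)^{\otimes r},\,V\otimes\bigotimes_{i}U(A_i)\Bigr)\simeq\RHom_{\kk^{\otimes_\QQ(N+1)}}\bigl(\kk,\,V\otimes\HH(r)^{\otimes I}\bigr).
\]
If $\kk=\QQ$, the right side is $V\otimes\HH(r)^{\otimes I}$, and the inverse equivalence is given by the action of $\HH(r)$.
\item Let $J,J'\subseteq I$. For functors of $(A_i)\in(\Alg^{\aug}_\HH)^I$, the spectrum
\[
\nat\Bigl(\bigotimes_{i\in J}\bU(A_i),\bigotimes_{i\in J'}\bU(A_i)\Bigr)
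\]
vanishes if $J\neq J'$. If $J=J'$, it has $\pi_0=\kk$ and no positive homotopy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M\colon\Mod_\kk^N\to\Mod_\kk$ be the tensor product. The source functor is $M\circ R$, where $R$ lists each $U(A_i)$ exactly $r$ times. The left adjoint of $R$ sends $(Y_{ij})$ to the family of free algebras on $Y_{i1}\oplus\dots\oplus Y_{ir}$. By adjunction, the spectrum in question is $\nat(M,G)$ with
\[
G(Y)=V\otimes\bigotimes_{i\in I}\ \bigoplus_{s\geq0}\HH(s)\otimes_{\Sigma_s}(Y_{i1}\oplus\dots\oplus Y_{ir})^{\otimes s}.
\]
Expanding the tensor powers gives $G=\bigoplus_{d\in\mathbb N^N}G_d$, where $G_d$ is homogeneous of degree $d_a$ in the $a$th variable. The multilinear summand is
\[
G_{(1,\dots,1)}=V\otimes\HH(r)^{\otimes I}\otimes M.
\]
Let $G^a$ be the sum of those $G_d$ for which $a$ is the first index with $d_a\neq1$. Then $G$ is the finite sum $G_{(1,\dots,1)}\oplus G^1\oplus\dots\oplus G^N$.

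We claim that $\nat(M,G^a)=0$. Let $u$ be the endomorphism of the identity functor of $\Mod_\kk^N$ which is $2$ on the $a$th factor and $1$ on the others. By naturality, every $\alpha\in\pi_\ast\nat(M,G^a)$ satisfies
\[
G^a(u)\circ\alpha=\alpha\circ M(u)=2\alpha.
\]
But $G^a(u)-2$ acts on $G_d$ by the nonzero scalar $2^{d_a}-2$, so it is an equivalence. Hence $\alpha=0$.

Functors $\Mod_\kk^N\to\Mod_\kk$ preserving colimits in each variable form a full subcategory of the functor category. Evaluation at $(\kk,\dots,\kk)$ identifies it with modules over $\kk^{\otimes_\QQ(N+1)}$. This computes $\nat(M,G_{(1,\dots,1)})$ and proves the formula. Finally, if we apply an operation to the generators of a free algebra and take the multilinear part, we recover the operation. This proves the assertion about the inverse.

(2) Use the same argument with $R(A)=(\bU A_i)_{i\in J}$. Its left adjoint gives the free augmented algebra on $Y_i$ for $i\in J$, and $\kk$ for $i\notin J$. The resulting functor $G$ is zero unless $J'\subseteq J$. Its multilinear summand is zero unless $J'=J$, in which case it is $M$, because $\HH(1)=\QQ$. It remains to note that $\nat(M,M)$ is the derived endomorphism complex of the module $\kk$ over the ordinary ring $\kk^{\otimes_\QQ(|J|+1)}$.
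\end{proof}

\subsection{The operad of monoidal operations}\label{sec:operations}

Let $\cA$ be $\Alg_\HH$ or $\Alg_\HH^{\aug}$. The $\infty$-category $\Fun^\otimes(\cA,\Mod_\kk)$ of tensor functors is symmetric monoidal under the pointwise tensor product.

\begin{definition}
The \textbf{operad of monoidal operations} $\End^\otimes_\cA(U)$ is the endomorphism operad of $U$ in $\Fun^\otimes(\cA,\Mod_\kk)$. Its space of $r$-ary operations is $\Nat^\otimes(U^{\otimes r},U)$.
\end{definition}

\begin{proposition}\label{prop:end}
\leavevmode
\begin{enumerate}
\item There is an equivalence of operads $c\colon\langle\HH\rangle\to\End^\otimes_{\Alg_\HH}(U)$, compatible with automorphisms of $\HH$.
\item For augmented algebras,
\[
\End^\otimes_{\Alg^{\aug}_\HH}(U)(r)\simeq\coprod_{S\subseteq\{1,\dots,r\}}\langle\HH\rangle(S).
\]
A point of the summand $S$ acts by applying the augmentation to the inputs outside $S$ and the given operation to the inputs in $S$.
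\end{enumerate}
\end{proposition}

We use two facts about lax symmetric monoidal functors $\cA\to\Mod_\kk$. First, they are the commutative algebras for Day convolution \cite[Section 2.2.6]{HA}, whose spaces of multimorphisms are
\begin{equation}\label{day}
\mathrm{Mul}\bigl((F_i)_{i\in I};G\bigr)=\Omega^\infty\nat\Bigl(\bigotimes_iF_i(A_i),\,G\bigl(\bigotimes_iA_i\bigr)\Bigr).
\end{equation}
Second, let $L$ be a tensor functor with right adjoint $R$. Then $R$ is lax symmetric monoidal, and the unit and counit are monoidal \cite[Corollary 7.3.2.7]{HA}. Therefore
\begin{equation}\label{mate}
\Nat^\otimes(FL,GL)\simeq\Nat^\otimes(FLR,G).
\end{equation}
Under \eqref{mate}, restriction of transformations along $L$ becomes precomposition with the counit $FLR\to F$.

\begin{lemma}\label{lem:fiber}
Let $F\colon\Alg_\HH\to\Mod_\kk$ be lax symmetric monoidal. The fiber of the evaluation map
\[
\Nat^\otimes(F,U)\longrightarrow\Map_{\CAlg_\kk}(F(\kk),\kk)
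\]
over a point $x$ is $\Nat^\otimes(F\otimes_{F(\kk),x}\kk,\,U)$, where the relative tensor product is formed pointwise.
\end{lemma}

\begin{proof}
The unit of $\Alg_\HH$ is initial. Hence the left adjoint of evaluation at the unit sends $V$ to the constant functor $\underline V$. This left adjoint is symmetric monoidal for Day convolution, and convolution with $\underline V$ is the pointwise tensor product with $V$. So the pushout of commutative algebras $F\leftarrow\underline{F(\kk)}\to\underline\kk$ is the pointwise relative tensor product. Mapping this pushout to $U$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:end}]
\emph{Construction of $c$.} For $R\in\CAlg_\kk$, let $E(R)$ be the endomorphism operad of $R\otimes U$ in $\Fun^\otimes(\Alg_\HH,\Mod_R)$. Base change makes $E$ a functor $\CAlg_\kk\to\Fun(T,\an)$, and $E(\kk)=\End^\otimes_{\Alg_\HH}(U)$.

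Let $R$ be a strict commutative dg algebra. A homomorphism $\HH^c(r)\to R$ is a cycle $h\in R\otimes_\QQ\HH(r)$ of degree zero with $\Delta h=h\otimes h$ and $\epsilon(h)=1$. It acts $R$-linearly on $R\otimes A$ for every dg $\HH$-algebra $A$. The two equations say that this action is a monoidal transformation. Thus the operad in sets $\Hom_{\cdga_\kk}(\HH^c,R)$ acts strictly on the tensor functor $R\otimes U$, compatibly with base change. Localizing, we obtain a transformation
\[
\Hom_{\cdga_\kk}(\HH^c,-)\longrightarrow E\circ\ell
\]
of functors $\cdga_\kk\to\Fun(T,\an)$, where $\ell\colon\cdga_\kk\to\CAlg_\kk$ is the localization.

Left Kan extension along $\ell$ is computed separately at each object of $T$, and it takes corepresentable functors to corepresentable functors. We therefore get a transformation $\Map_{\CAlg_\kk}(\HH^c,-)\to E$. Let $c$ be its value at $\kk$. The construction is compatible with automorphisms of $\HH$. By the Yoneda lemma, in arity $r$ it is given by
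\begin{equation}\label{formula}
c(x)=(x\otimes\id)\circ\gamma,
\end{equation}
where $\gamma\colon U^{\otimes r}\to\HH^c(r)\otimes U$ is the monoidal transformation adjoint to the action of $\HH(r)$.

\emph{The computation over $\QQ$.} Let $U_\QQ$ be the forgetful functor on the $\infty$-category $\cA_\QQ$ of $\HH$-algebras over $\QQ$, and put $B=\Hom_\QQ(\HH(r),\QQ)$. We claim that for every $R\in\CAlg_\QQ$, formula \eqref{formula} defines an equivalence
\begin{equation}\label{overQ}
\Map_{\CAlg_\QQ}(B,R)\longrightarrow\Nat^\otimes(U_\QQ^{\otimes r},R\otimes U_\QQ).
\end{equation}

The functor $(V,A)\mapsto V\otimes U_\QQ(A)$ is symmetric monoidal. So $V\mapsto V\otimes U_\QQ$ is a map of $\infty$-operads from $\Mod_\QQ$ to $\Fun(\cA_\QQ,\Mod_\QQ)$ with Day convolution. The map \eqref{overQ} applies this map of $\infty$-operads and then precomposes with $\gamma$.

Commutative algebras $X,Y$ in an $\infty$-operad are sections of its projection to $\mathrm{Fin}_\ast$. The end formula for natural transformations \cite[Proposition 5.1]{GHN} therefore gives
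\[
\Map_{\CAlg}(X,Y)\simeq\lim_{\alpha\colon\langle p\rangle\to\langle q\rangle}\ \prod_{j=1}^q\mathrm{Mul}\bigl((X)_{i\in\alpha^{-1}(j)};Y\bigr),
\]
where the limit is over the twisted arrow category of $\mathrm{Fin}_\ast$. This formula is natural in $X$, in $Y$, and in the $\infty$-operad. By \eqref{day}, it exhibits \eqref{overQ} as a limit of products of the maps
\[
\Map_{\Mod_\QQ}(B^{\otimes I},R)\simeq\Omega^\infty\bigl(R\otimes\HH(r)^{\otimes I}\bigr)\longrightarrow\Omega^\infty\nat\Bigl(\bigotimes_{i\in I}U_\QQ(A_i)^{\otimes r},\,R\otimes\bigotimes_{i\in I}U_\QQ(A_i)\Bigr)
\]
given by the action of $\HH(r)$. These are equivalences by Lemma \ref{lem:nat}(1), which proves the claim.

\emph{Passage to $\kk$.} Let $L\colon\cA_\QQ\to\Alg_\HH$ be extension of scalars, and consider
\[
\langle\HH\rangle(r)\xrightarrow{\ c\ }\Nat^\otimes(U^{\otimes r},U)\xrightarrow{\ L^\ast\ }\Nat^\otimes(U^{\otimes r}L,UL)\simeq\Nat^\otimes(U_\QQ^{\otimes r},\kk\otimes U_\QQ).
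\]
The last equivalence is the adjunction between $\Mod_\QQ$ and $\Mod_\kk$. The composite is \eqref{overQ} for $R=\kk$, hence an equivalence. It therefore suffices to show that $L^\ast$ is the inclusion of a union of components.

By \eqref{mate}, the target of $L^\ast$ is $\Nat^\otimes(F,U)$ with $F(A)=(\kk\otimes_\QQ A)^{\otimes r}$. The algebra $F(\kk)=(\kk\otimes_\QQ\kk)^{\otimes r}$ is an ordinary ring, so $\Map_{\CAlg_\kk}(F(\kk),\kk)$ is discrete. The counit $F\to U^{\otimes r}$ induces an equivalence $F\otimes_{F(\kk)}\kk\simeq U^{\otimes r}$, where $F(\kk)\to\kk$ is multiplication. By Lemma \ref{lem:fiber}, $L^\ast$ is the inclusion of a fiber of a map to a discrete space. This proves (1).

\emph{Augmented algebras.} The forgetful tensor functor $\Alg_\HH^{\aug}\to\Alg_\HH$ has right adjoint $A\mapsto\kk\times A$. By \eqref{mate}, the space in (2) is $\Nat^\otimes(F,U)$ for the functor
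\[
F(A)=(\kk\times A)^{\otimes r}=\prod_{S\subseteq\{1,\dots,r\}}A^{\otimes S}
\]
on $\Alg_\HH$. Now $F(\kk)$ is a product of copies of $\kk$ indexed by the subsets $S$. Its space of $\kk$-points is the set of these subsets, and the base change of $F$ along $S$ is the factor $U^{\otimes S}$. Lemma \ref{lem:fiber} and part (1) give the decomposition. The summand $S$ is included by precomposition with the projection $F\to U^{\otimes S}$. Under \eqref{mate}, this amounts to applying the augmentation outside $S$.
\end{proof}

\subsection{Recovering the underlying complex}\label{sec:forgetful}

\begin{proposition}\label{prop:forget}
Let $F\colon\cA\to\cB$ be a tensor equivalence, where $(\cA,\cB)$ is $(\Alg_\HH,\Alg_\OO)$ or $(\Alg^{\aug}_\HH,\Alg^{\aug}_\OO)$.
\begin{enumerate}
\item There is a unique automorphism $\sigma$ of $\kk$ such that $UF\simeq\sigma^\ast U$ as plain functors.
\item If $F$ is linear, the space of monoidal equivalences $UF\simeq U$ is contractible.
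\end{enumerate}
\end{proposition}

\begin{proof}
(1) In both cases $F$ induces an equivalence on augmented algebras. For both $\HH$ and $\OO$, the functor $\bU$ induces an equivalence $\Sp(\Alg^{\aug})\simeq\Mod_\kk$ on stabilizations. Indeed, $\bU$ is monadic, and by \eqref{free} the linearization of its monad is the identity; see \cite[Corollary 6.2.2.17]{HA}.

Let $t(V)=\kk\oplus V$ be the square-zero extension, regarded as an $\HH$-algebra through the counit of $\HH$. The functor $t$ preserves finite limits and $\bU t=\id$. So $\Sp(t)$ is an equivalence, and hence so is
\[
K=\bU\circ F\circ t\colon\Mod_\kk\longrightarrow\Mod_\kk.
\]
An autoequivalence of $\Mod_\kk$ sends $\kk$ to an indecomposable object, hence to some $\kk[d]$. It is then determined by its action on $\End(\kk)=\kk$. Thus $K\simeq\sigma^\ast[d]$ for an automorphism $\sigma$ of $\kk$.

Write $t(\kk)=\kk[\varepsilon]$. For $A\in\cA$ there is a natural square
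\[
\begin{tikzcd}
t(UA)=\kk\oplus A\varepsilon \arrow[r]\arrow[d] & A\otimes\kk[\varepsilon]\arrow[d]\\
\kk\arrow[r] & A.
\end{tikzcd}
\]
It is a strict pullback along a surjection, hence a pullback in $\cA$. The functor $UF$ preserves pullbacks and tensor products. Applying it and taking vertical fibers gives a natural equivalence
\[
K(UA)\simeq UF(A)\otimes K(\kk).
\]
The shifts cancel, and $UF\simeq\sigma^\ast U$. If $\sigma^\ast U\simeq U$, then composing with $t$ and taking the fiber over $t(0)$ gives $\sigma^\ast\simeq\id$. Hence $\sigma$ is unique.

(2) A plain equivalence $UF\simeq U$ gives $U$ a second commutative algebra structure for Day convolution. By \eqref{day} and Lemma \ref{lem:nat}, the spaces $\mathrm{Mul}(U,\dots,U;U)$ are discrete. Here we use part (1) of the lemma with $r=1$ and $V=\kk$ in the unital case, and part (2) in the augmented case. A commutative algebra structure on $U$ is therefore determined by its unit and its binary multiplication.

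In the unital case, these are scalar multiples of the standard ones. After rescaling $U$ the unit is standard, and the unit axiom then forces the multiplication to be standard.

In the augmented case, we first rescale the summand $\kk$ of $U$ to make the unit standard. The multiplication is given by four scalars, acting on the summands
\[
\kk,\qquad\bU A,\qquad\bU B,\qquad\bU A\otimes\bU B
\]
of $UA\otimes UB$. The first three equal $1$ by the unit axiom. The fourth is invertible because $UF$ is a tensor functor, and it becomes $1$ after rescaling $\bU$.

So a monoidal equivalence $UF\simeq U$ exists. The space of them is a torsor under the invertible part of $\End_\cA^\otimes(U)(1)$, which is contractible by Proposition \ref{prop:end}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cA$ be $\Alg_\HH$ or $\Alg_\HH^{\aug}$. There is an equivalence
\[
\Fun^\otimes(\cA,\Alg_\OO(\Mod_\kk))\simeq\Alg_\OO(\Fun^\otimes(\cA,\Mod_\kk)),
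\]
since both sides consist of the bifunctors of $\infty$-operads from $(\cA,\OO)$ to $\Mod_\kk$ which are symmetric monoidal in the first variable. Taking fibers over $U$, we see that tensor functors $\cA\to\Alg_\OO$ over $\Mod_\kk$ are the same as operad maps $\OO\to\End_\cA^\otimes(U)$. Proposition \ref{prop:end}(1) now identifies the spaces (1) and (2).

In $\cA=\Alg_\HH^{\aug}$ the unit is terminal, so a tensor functor $\cA\to\Alg_\OO$ lifts uniquely to $\Alg_\OO^{\aug}$. Consider a map $\OO\to\End^\otimes_\cA(U)$. Inserting the unit into all inputs but the $i$th turns any operation of $\OO$ into the identity, since $\OO(1)\simeq\ast$. For an operation in the summand $S$ of Proposition \ref{prop:end}(2), the same insertion gives the identity only if $i\in S$. So the map lands in the summands $S=\{1,\dots,r\}$, which form the suboperad $\langle\HH\rangle$. This identifies (1) and (3). The stated compatibilities are clear from the construction.

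By \cite[Corollary 4.7.3.16]{HA}, applied to $U$ or to $\bU$, the functor $\varphi^\ast$ is an equivalence if and only if it preserves free algebras. By \eqref{formula}, the action of $\OO(r)$ on $\varphi^\ast A$ factors through the map $C_\ast(\OO(r);\kk)\to\kk\otimes\HH(r)$ induced by $\varphi$. So these maps induce the comparison between the free algebras \eqref{free} on cohomology. If they are quasi-isomorphisms, the comparison is an equivalence. The converse follows by taking the multilinear part for $X=\kk^r$.

Thus $\kk$-equivalences correspond to tensor equivalences $F$ equipped with a monoidal equivalence $UF\simeq U$. The remaining assertions follow from Proposition \ref{prop:forget}.
\end{proof}

\begin{corollary}\label{cor:GT}
For $n\geq2$, there is an equivalence of groups $\Aut^\otimes(\Alg_{\EE_n}(\Mod_\QQ))\simeq\Aut(\EE_n^\QQ)$. In particular,
\[
\pi_0\Aut^\otimes\bigl(\Alg_{\EE_2}(\Mod_\QQ)\bigr)\cong\GT(\QQ).
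\]
\end{corollary}

\begin{proof}
Let $\kk=\QQ$. Choose a formality morphism $\varphi$ and use $\varphi^\ast$ to replace $\Alg_{\EE_n}$ by $\Alg_{\PP_n}$. By Proposition \ref{prop:forget}, a tensor autoequivalence $\Theta$ of $\Alg_{\PP_n}$ preserves the tensor functor $U$ in an essentially unique way. Precomposition with $\Theta^{-1}$ therefore defines a homomorphism
\[
\Aut^\otimes(\Alg_{\PP_n})\longrightarrow\Aut\bigl(\End_{\Alg_{\PP_n}}^\otimes(U)\bigr)\simeq\Aut(\EE_n^\QQ).
\]
Its composite with $g\mapsto g\varphi$ sends $\Theta$ to the formality morphism corresponding to $\varphi^\ast\circ\Theta^{-1}$. By Theorem \ref{thm:main}, this composite is an equivalence onto the space of formality morphisms. Now apply Theorem \ref{thm:FW}(3).
\end{proof}

\begin{remark}
The algebra $\PP_1^c(r)$ is a local ring with residue field $\kk$, so $\langle\PP_1\rangle$ is the terminal operad. Theorem \ref{thm:main} shows that there is no tensor equivalence $\Alg_{\PP_1}\simeq\Alg_{\EE_1}$. The square \eqref{square} therefore exists only for $n\geq2$.
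\end{remark}

\section{Comparison of the two additivity theorems}

\subsection{Safronov's conjecture}

By a \textbf{quantization functor} we mean a linear tensor equivalence $\Phi\colon\Alg^{\aug}_{\PP_n}\to\Alg^{\aug}_{\EE_n}$, with $n\geq 2$. By Theorem \ref{thm:main}, it has the form $\varphi^\ast$ for a unique class of formality morphisms $\varphi$, however it was constructed. It also extends uniquely to unital algebras. The degree of $\varphi$ is the scalar $\lambda$ such that the Browder bracket of $\Phi(A)$ is $\lambda$ times the Poisson bracket of $A$. Moreover, $\varphi$ is even if and only if
\[
\rho^\ast\circ\Phi\simeq\Phi\circ\tau^\ast
\]
as tensor functors. We use the words degree, normalized and even for $\Phi$ accordingly, and put $\Phi_n^{\can}=(\varphi_n^{\can})^\ast$ for $n\geq3$.

\begin{theorem}\label{thm:additivity}
Let $n\geq2$, and let $\Phi_n$ be any normalized quantization functor. There is an equivalence of tensor functors
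\[
\Alg_{\EE_1}(\Phi_n)\circ\add\simeq D\circ\Phi^{\can}_{n+1}.
\]
Consequently, the square \eqref{square} of tensor functors commutes for a normalized $\Phi_{n+1}$ if and only if $\Phi_{n+1}$ is even. This condition is automatic unless $n\equiv2\pmod4$.
\end{theorem}

\begin{proof}
Consider the composite
\[
S(\Phi_n)=D^{-1}\circ\Alg_{\EE_1}(\Phi_n)\circ\add\colon\Alg_{\PP_{n+1}}^{\aug}\longrightarrow\Alg_{\EE_{n+1}}^{\aug}.
\]
It is a linear tensor equivalence by Theorem \ref{thm:saf}. By Theorem \ref{thm:main}, it is induced by a formality morphism of $\EE_{n+1}$. This morphism is normalized by Proposition \ref{prop:degree}. It is even, because \eqref{dunnrev} and Lemma \ref{lem:addrev} give equivalences of tensor functors
\begin{align*}
\rho^\ast\circ S(\Phi_n)&\simeq D^{-1}\circ\rev\circ\Alg_{\EE_1}(\Phi_n)\circ\add\\
&\simeq D^{-1}\circ\Alg_{\EE_1}(\Phi_n)\circ\rev\circ\add\\
&\simeq S(\Phi_n)\circ\tau^\ast.
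\end{align*}
The reflection here is in the new coordinate, so $\Phi_n$ itself need not be even. Since $n+1\geq3$, Corollary \ref{cor:can} shows that $S(\Phi_n)\simeq\Phi_{n+1}^{\can}$.

The square \eqref{square} commutes if and only if $\Phi_{n+1}\simeq S(\Phi_n)$. The last two assertions thus follow from Theorem \ref{thm:main} and Corollary \ref{cor:can}.
\end{proof}

\begin{remark}
By Theorem \ref{thm:main}, the functor $\add$ extends uniquely to a tensor equivalence on unital algebras, and Theorem \ref{thm:additivity} holds for this extension as well.
\end{remark}

The proof used only formal properties of $\add$, and these characterize it.

\begin{corollary}\label{cor:unique}
Let $n\geq2$, and let $a\colon\Alg^{\aug}_{\PP_{n+1}}\to\Alg_{\EE_1}(\Alg^{\aug}_{\PP_n})$ be a linear tensor equivalence. If $n\equiv2\pmod4$, assume also that $a\circ\tau^\ast\simeq\rev\circ a$ as tensor functors. Then $a$ is equivalent to $\add$ after rescaling the bracket of $\PP_{n+1}$.
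\end{corollary}

\begin{proof}
Choose a normalized $\Phi_n$. After rescaling, the quantization functor $D^{-1}\circ\Alg_{\EE_1}(\Phi_n)\circ a$ is normalized. It is even, by Corollary \ref{cor:can} if $n\not\equiv 2\pmod 4$, and by the computation in the preceding proof otherwise. So it is equivalent to $\Phi_{n+1}^{\can}\simeq S(\Phi_n)$. Cancel $D^{-1}\circ\Alg_{\EE_1}(\Phi_n)$.
\end{proof}

\begin{remark}
An $n$-shifted coisotropic structure involves an action of $\add(A)$ on a $\PP_n$-algebra $B$, where $A$ is a $\PP_{n+1}$-algebra. For $n\geq2$, it is quantized in \cite[Theorem 5.15]{MS2} using the formality of $\EE_n$. The ambient Poisson structure is quantized in \cite{CPTVV} using the formality of $\EE_{n+1}$. At the level of algebras, Theorem \ref{thm:additivity} reconciles the two: the $\EE_{n+1}$-algebra acting on $\Phi_n(B)$ is $\Phi_{n+1}^{\can}(A)$.
\end{remark}

\subsection{Applications to centers}\label{sec:centers}

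The \textbf{center} $\ZZZ(A)$ of an object $A$ of a symmetric monoidal $\infty$-category $\cA$ is the final $\EE_1$-algebra in $\cA$ acting on $A$ \cite[Section 5.3.1]{HA}. Centers exist in $\Alg_{\PP_n}^{\aug}$ by \cite[Proposition 13]{Far}, and hence in $\Alg^{\aug}_{\EE_n}$. We regard them as $\PP_{n+1}$-algebras through $\add$ and as $\EE_{n+1}$-algebras through $D$, respectively. In this subsection $n\geq2$ and $\Phi_n$ is normalized.

For a non-unital dg $\PP_n$-algebra $A$, let $Z_{\mathrm{MS}}(A)$ be its Poisson deformation complex, including the term of arity zero, with the homotopy $\PP_{n+1}$-structure given by braces \cite{CW,MS1}. Farr's theorem \cite[Theorem 26]{Far} states that $\ZZZ(A)\simeq Z_{\mathrm{MS}}(A)$ as $\PP_{n+1}$-algebras. When quoting it, we keep the assumption made there that $A$ is concentrated in non-positive degrees.

\begin{corollary}\label{cor:center}
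For $A\in\Alg^{\aug}_{\PP_n}$, there is an equivalence of augmented $\EE_{n+1}$-algebras
\[
\ZZZ(\Phi_nA)\simeq\Phi_{n+1}^{\can}\ZZZ(A).
\]
In particular, if $A$ is a non-unital dg $\PP_n$-algebra in non-positive degrees, then $\ZZZ(\Phi_nA)\simeq\Phi_{n+1}^{\can}Z_{\mathrm{MS}}(A)$.
\end{corollary}

\begin{proof}
A tensor equivalence preserves centers, so $D\,\ZZZ(\Phi_nA)\simeq\Alg_{\EE_1}(\Phi_n)(\add\,\ZZZ(A))$. By Theorem \ref{thm:additivity}, the right side is $D\,\Phi^{\can}_{n+1}\ZZZ(A)$.
\end{proof}

For a unital $\EE_n$-algebra $B$, the center in $\Alg_{\EE_n}$ is the $\EE_n$-Hochschild complex, that is, the complex of $\EE_n$-module endomorphisms of $B$ \cite[Theorem 5.3.1.30]{HA}.

\begin{corollary}\label{cor:HKR}
Let $A$ be a smooth finitely presented commutative $\kk$-algebra, and let $\ZZZ_{\EE_n}(A)$ be its center in $\Alg_{\EE_n}$. There is an equivalence of unital $\EE_{n+1}$-algebras
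\[
\ZZZ_{\EE_n}(A)\simeq\Phi_{n+1}^{\can}\bigl(\Sym_A(\Der_\kk(A)[-n])\bigr),
\]
where polyvector fields carry the zero differential and the Schouten bracket.
\end{corollary}

\begin{proof}
Forgetting the unit of an algebra $B$ corresponds to the functor $j(B)=\kk\times B$, which is right adjoint to $\Alg_{\EE_n}^{\aug}\to\Alg_{\EE_n}$. We first check that $j$ preserves centers. It is lax symmetric monoidal, so $j\ZZZ(B)$ acts on $jB$. By adjunction, the centralizer of $\id_{jB}$ is obtained by applying $j$ to the centralizer of the projection $\kk\times B\to B$. By \cite[Theorem 5.3.1.30]{HA}, the latter is the complex of maps $\kk\times B\to B$ of $\EE_n$-modules over $\kk\times B$. The projection is the localization at a central idempotent, so this is the complex of $\EE_n$-module endomorphisms of $B$ over $B$. Thus $j\ZZZ(B)$ is the centralizer of $\id_{jB}$, and hence the center of $jB$ by \cite[Proposition 5.3.1.8]{HA}.

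Next, apply Theorem \ref{thm:main} to the commutative operad, whose realization is terminal. It shows that there is only one tensor functor from commutative algebras to $\EE_n$-algebras over $\Mod_\kk$. So $\Phi_n$ sends $A$, with the zero bracket, to its underlying $\EE_n$-algebra.

Corollary \ref{cor:center} now gives $\ZZZ_{\EE_n}(A)\simeq\Phi^{\can}_{n+1}Z_{\mathrm{MS}}(A)$ as non-unital algebras. By \cite{CW}, the Hochschild--Kostant--Rosenberg map $\Sym_A(\Der_\kk(A)[-n])\to Z_{\mathrm{MS}}(A)$ is a quasi-isomorphism of homotopy $\PP_{n+1}$-algebras; see also \cite[Section 3]{MS1}. Finally, an equivalence between the underlying non-unital algebras of two unital $\EE_{n+1}$-algebras lifts to a unital equivalence \cite[Theorem 5.4.4.5]{HA}.
\end{proof}

\begin{corollary}\label{cor:conjugate}
Let $\Theta$ be a linear tensor autoequivalence of $\Alg_{\EE_n}$ which preserves the Browder bracket. Then $\Alg_{\EE_1}(\Theta)$ is equivalent to the identity as a tensor functor. For every $\EE_n$-algebra $B$, we have
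\[
\ZZZ(\Theta B)\simeq\ZZZ(B)
\]
as $\EE_{n+1}$-algebras. This applies in particular to the action of $\GT_1(\QQ)$ on rational $\EE_2$-algebras.
\end{corollary}

\begin{proof}
Let $\Theta'=D^{-1}\circ\Alg_{\EE_1}(\Theta)\circ D$. Both $\Phi_n$ and $\Theta\circ\Phi_n$ are normalized. Applying Theorem \ref{thm:additivity} to each of them gives $\Theta'\circ\Phi_{n+1}^{\can}\simeq\Phi_{n+1}^{\can}$ on augmented algebras. By Theorem \ref{thm:main}, the same holds on unital algebras, so $\Theta'\simeq\id$. Therefore $\ZZZ(\Theta B)\simeq\Theta'\ZZZ(B)\simeq\ZZZ(B)$.
\end{proof}

\appendix

\section{Compatibility of the brackets}\label{appendix}

We show that additivity introduces no scalar factor between the two brackets, apart from a sign which is fixed by a choice of orientation. Recall that $S(\Phi)=D^{-1}\circ\Alg_{\EE_1}(\Phi)\circ\add$.

\begin{proposition}\label{prop:degree}
For $n\geq2$ there is a sign $\epsilon_n$ such that $\deg S(\Phi)=\epsilon_n\deg\Phi$ for every quantization functor $\Phi\colon\Alg^{\aug}_{\PP_n}\to\Alg^{\aug}_{\EE_n}$.
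\end{proposition}

Reversing the orientation of $S^n$ changes $\epsilon_n$. Throughout the paper, we orient $S^1$ arbitrarily and then orient the higher spheres inductively so that $\epsilon_n=1$.

The proof describes the bracket in dimension $n+1$ as a secondary operation. Let $\cA$ be $\Alg^{\aug}_{\PP_n}$ or $\Alg^{\aug}_{\EE_n}$, and let $\beta\in\pi_{n-1}\nat(\bU\otimes\bU,\bU)$. For $A,B\in\cA$, consider the operation
\[
\beta^{A,B}\colon\bU A\otimes\bU B\longrightarrow\bU(A\otimes B),\qquad x\otimes y\longmapsto\beta(x\otimes1,1\otimes y).
\]
The spectrum of natural transformations between these functors of $(A,B)$ has no positive homotopy groups. For $\PP_n$ this is Lemma \ref{lem:nat}(2), and for $\EE_n$ it follows by applying any quantization functor. Since $n\geq2$, the operation $\beta^{A,B}$ has a natural nullhomotopy, unique up to homotopy.

Now let $A$ be an $\EE_1$-algebra in $\cA$, with multiplication $\mu\colon A\otimes A\to A$. The unit constraints identify both $\mu\circ\beta^{A,A}$ and $\mu^{\op}\circ\beta^{A,A}$ with $\beta$. This gives two nullhomotopies of $\beta$. Their difference is a class
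\[
s(\beta)\in\pi_n\nat(\bU\otimes\bU,\bU)
\]
of natural operations on $\Alg_{\EE_1}(\cA)$. The assignment $\beta\mapsto s(\beta)$ is $\kk$-linear and is preserved by tensor equivalences over $\Mod_\kk$.

\begin{lemma}\label{lem:sE}
Under Dunn additivity, $s(\beta_n)=\pm\beta_{n+1}$.
\end{lemma}

\begin{proof}
Identify $\EE_{n+1}(2)$ with $S^n\subset\mathbb R\times\mathbb R^n$ by taking the direction between the centers of the two cubes. Then $\EE_n(2)$ is the equator. For $p\in\EE_n(2)$, we have $p(x\otimes1,1\otimes y)=p(x,1)\otimes p(1,y)$. The contractibility of $\EE_n(1)$ thus gives a natural nullhomotopy of $\beta_n^{A,B}$, which by uniqueness is the one used above.

Let $A$ be an $\EE_{n+1}$-algebra, and let $\mu$ be given by $m\in\EE_1(2)$. The operation $\mu(p(x\otimes1,1\otimes y))$ is given by two diagonally opposite cubes of the grid $m\times p\in\EE_{n+1}(4)$. Stretching these cubes in the first direction gives the identification with $p(x,y)$. Stretching them in the other $n$ directions gives the nullhomotopy. During both motions, the direction between the centers stays in one closed hemisphere. For $\mu^{\op}$ it stays in the other. The two nullhomotopies therefore contract the equator in the two hemispheres, and their difference is a fundamental class of $S^n$.
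\end{proof}

\begin{lemma}\label{lem:sP}
Under Poisson additivity, $s(b_n)=\pm b_{n+1}$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:forget} applied to $S(\Phi)$, there is a unique monoidal identification $U\circ\add\simeq U$. It preserves products on cohomology, since these are given by the connected spaces $\langle\PP_n\rangle(2)$ and $\langle\PP_{n+1}\rangle(2)$ of monoidal operations.

We first make this identification explicit. For a coaugmented $\PP_n$-coalgebra $C$ and $z\in\overline C$, let $e(z)$ be the corresponding generator of $\Cobar(C)$. The inclusion $\g\subset\mathcal U(\g)$ induces a natural map of commutative dg algebras
\[
\Sym(\g[-n])\longrightarrow\Cobar(\mathcal U(\g)),\qquad x\longmapsto\pm e(x).
\]
By Lemma \ref{lem:nat}(2), on augmentation ideals it is a scalar multiple of the monoidal identification. It is multiplicative and nonzero on cohomology, so the scalar is $1$.

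The proof of Lemma \ref{lem:nat} shows that, on $\Alg^{\aug}_{\PP_{n+1}}$, the group $\pi_n\nat(\bU\otimes\bU,\bU)$ is spanned by $b_{n+1}$. It thus suffices to evaluate $s(b_n)$ on one example. Let $\g$ be an ordinary Lie algebra with zero cobracket, let $x,y\in\g$ satisfy $[x,y]\neq0$, and put $C=\mathcal U(\g)$. The multiplication of $\add(\Sym(\g[-n]))$ is the zigzag
\[
\Cobar(C)\otimes\Cobar(C)\xleftarrow[\ \simeq\ ]{\ q\ }\Cobar(C\otimes C)\xrightarrow{\ \Cobar(\mu)\ }\Cobar(C).
\]
Here the monoidal comparison map $q$ sends $e(z\otimes1)$ to $e(z)\otimes1$ and $e(1\otimes z)$ to $1\otimes e(z)$, and it kills $e(z\otimes z')$ for $z,z'\in\overline C$.

In a tensor product of strict Poisson algebras, $b_n^{A,B}$ vanishes identically, so its natural nullhomotopy is zero. Since $x$ and $y$ are primitive and the cobracket vanishes, the element $h=e(x\otimes y)$ satisfies
\[
dh=\pm\{e(x\otimes1),e(1\otimes y)\},\qquad q(h)=0.
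\]
Hence $\pm h$ lifts the natural nullhomotopy through $q$. Its images under the multiplication and its opposite are $\pm e(xy)$ and $\pm e(yx)$, with the same sign. The unit constraints are strict. Therefore
\[
s(b_n)\bigl(e(x),e(y)\bigr)=\pm e(xy-yx)=\pm e([x,y]),
\]
which is the bracket of $\Sym(\g[-n])$ up to sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
Let $\lambda=\deg\Phi$, so that $\beta_n$ pulls back to $\lambda b_n$ along $\Phi$. Then $s(\beta_n)$ pulls back to $\lambda\,s(b_n)$ along $\Alg_{\EE_1}(\Phi)$. By Lemmas \ref{lem:sE} and \ref{lem:sP}, the class $\beta_{n+1}$ pulls back to $\pm\lambda b_{n+1}$ along $S(\Phi)$, with a sign that does not depend on $\Phi$.
\end{proof}

\begin{thebibliography}{CPTVV}

\bibitem[Ber]{Ber} J.~E.~Bergner, \emph{Rigidification of algebras over multi-sorted theories}, Algebr. Geom. Topol. 6 (2006).

\bibitem[BH]{BH} P.~Boavida de Brito and G.~Horel, \emph{On the formality of the little disks operad in positive characteristic}, arXiv:1903.09191.

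\bibitem[CHH]{CHH} H.~Chu, R.~Haugseng and G.~Heuts, \emph{Two models for the homotopy theory of $\infty$-operads}, J. Topol. 11 (2018).

\bibitem[CPTVV]{CPTVV} D.~Calaque, T.~Pantev, B.~To\"en, M.~Vaqui\'e and G.~Vezzosi, \emph{Shifted Poisson structures and deformation quantization}, J. Topol. 10 (2017); arXiv:1506.03699.

\bibitem[CW]{CW} D.~Calaque and T.~Willwacher, \emph{Triviality of the higher formality theorem}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1310.4605.

\bibitem[Far]{Far} S.~M.~Farr, \emph{The center is the formal internal automorphism group}, arXiv:2610.31411.

\bibitem[Fre]{Fre} B.~Fresse, \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups}, Math. Surveys Monogr. 217, Amer. Math. Soc., 2017.

\bibitem[FTW1]{FTW1} B.~Fresse, V.~Turchin and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.

\bibitem[FTW2]{FTW2} B.~Fresse, V.~Turchin and T.~Willwacher, \emph{The homotopy theory of operad subcategories}, J. Homotopy Relat. Struct. 13 (2018).

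\bibitem[FW1]{FW1} B.~Fresse and T.~Willwacher, \emph{The intrinsic formality of $E_n$-operads}, J. Eur. Math. Soc. 22 (2020); arXiv:1503.08699.

\bibitem[FW2]{FW2} B.~Fresse and T.~Willwacher, \emph{Mapping spaces for dg Hopf cooperads and homotopy automorphisms of the rationalization of $E_n$-operads}, arXiv:2003.02939.

\bibitem[GHN]{GHN} D.~Gepner, R.~Haugseng and T.~Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. 22 (2017).

\bibitem[GTZ]{GTZ} G.~Ginot, T.~Tradler and M.~Zeinalian, \emph{Higher Hochschild cohomology, brane topology and centralizers of $E_n$-algebra maps}, arXiv:1205.7056.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).

\bibitem[LV]{LV} P.~Lambrechts and I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

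\bibitem[MS1]{MS1} V.~Melani and P.~Safronov, \emph{Derived coisotropic structures I: affine case}, Selecta Math. 24 (2018); arXiv:1608.01482.

\bibitem[MS2]{MS2} V.~Melani and P.~Safronov, \emph{Derived coisotropic structures II: stacks and quantization}, Selecta Math. 24 (2018); arXiv:1704.03201.

\bibitem[Saf1]{Saf1} P.~Safronov, \emph{Braces and Poisson additivity}, Compos. Math. 154 (2018); arXiv:1611.09668.

\bibitem[Saf2]{Saf2} P.~Safronov, \emph{Lectures on shifted Poisson geometry}, arXiv:1709.07698.

\bibitem[Tam]{Tam} D.~Tamarkin, \emph{Formality of chain operad of little discs}, Lett. Math. Phys. 66 (2003).

\bibitem[Toe]{Toe} B.~To\"en, \emph{Operations on derived moduli spaces of branes}, arXiv:1307.0405.

\end{thebibliography}

\end{document}
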